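\documentclass[11pt,a4paper,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{NotationConventions}{{\bf Notation and conventions}}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Bcal}{\mathscr{B}}
\newcommand{\Ccal}{\mathscr{C}}
\newcommand{\Lcal}{\mathscr{L}}
\newcommand{\Pcal}{\mathscr{P}}
\newcommand{\Scal}{\mathscr{S}}
\newcommand{\Vcal}{\mathscr{V}}
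\newcommand{\Ycal}{\mathscr{Y}}
\newcommand{\GM}{\mathscr{GM}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\gfrak}{\mathfrak{g}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Loc}{\operatorname{\mathbf{Loc}}}
\newcommand{\ev}{\operatorname{ev}}

\begin{document}

\title{$K$-theory and $\infty$-local systems for Hamiltonian fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a closed symplectic manifold. We prove that the integral complex $K$-theory of a Hamiltonian fibration with fibre $M$, over any finite complex, is determined by the restriction of the fibration to the $3$-skeleton. More precisely, its Gauss-Manin $\infty$-local system of $K$-modules sees only $\pi_1$ and $\pi_2$ of the Hamiltonian group. In particular, every Hamiltonian fibration over a $3$-connected finite complex has the $K$-theory of a product. This is false for integral cohomology and for complex cobordism, but it implies that the cohomology mod $p$ of such a fibration splits whenever $2p\geq \dim M$. The proof combines Seidel maps in families with a localization theorem that comes from the Lie algebra models of $v_1$-periodic homotopy theory.
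\end{abstract}

\tableofcontents

\section{Introduction}
A fibre bundle $P\to X$ determines an $\infty$-local system on $X$, its Gauss-Manin system, which records the chains on the fibres and all their higher parallel transport. For real coefficients and a compact connected structure group $G$, such systems are governed by infinitesimal data. Arias Abad, Pineda Montoya and Quintero V\'elez \cite{APQ} identify the $\infty$-local systems on $BG$ with basic $\gfrak$-$L_\infty$ spaces, and carry them to $X$ by a Chern-Weil functor. Like classical Chern-Weil theory, their description discards torsion and uses a finite-dimensional group. We ask what governs the Gauss-Manin system once both restrictions are lifted. Our coefficients are integral complex $K$-theory, and our structure group is the group $\Ham$ of Hamiltonian diffeomorphisms of a closed symplectic manifold $M$.

The first question about a Gauss-Manin system is whether it is constant, in which case $P$ has the cohomology of $X\times M$ and is said to \emph{split}. For a compact connected subgroup of $\Ham$, rational splitting goes back to Atiyah-Bott and Kirwan \cite{AtiyahBott,Kirwan}. Lalonde and McDuff \cite{LM} raised the question for $\Ham$ itself. The following splitting theorems hold for every fibre.
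\begin{center}
\begin{tabular}{|c|c|c|}
\hline
{\bf Coefficients} & {\bf Base} & {\bf Reference}\\ \hline
$\QQ$ & $S^2$ & \cite{LMP,McDuff}\\
$\QQ$ & Dimension at most $3$; coadjoint orbits & \cite{LM}\\
Complex oriented & $S^2$; products of Grassmannians & \cite{AMS,BP}\\
Any field & Stably rational smooth projective varieties & \cite{BPX}\\ \hline
\end{tabular}
\end{center}
The results that see torsion use a supply of holomorphic spheres in the base. Some restriction is unavoidable, because the flag bundle $G/T\to BT\to BG$ does not split at the torsion primes of $G$. However, $K$-theory behaves better in this example. If $G$ is simply connected, the theorem of Pittie and Steinberg \cite{Pittie,Steinberg} makes the flag bundle split in $K$-theory at all primes; see \cite{HL} for other Hamiltonian actions of compact groups. We show that this is an instance of a general phenomenon.

Let $\overline{B}$ be the space obtained from $B\Ham$ by killing the torsion subgroup of $\pi_3$ and all higher homotopy groups. It has at most two nonzero homotopy groups,
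$$
\pi_2\overline{B}=\pi_1\Ham,\qquad \pi_3\overline{B}=(\pi_2\Ham)/\text{torsion}.
$$
The \emph{characteristic map} of a Hamiltonian fibration $P\to X$ is the composite $X\to B\Ham\to\overline{B}$. By obstruction theory, its homotopy class is determined by the restriction of $P$ to the $3$-skeleton of $X$. It is null if $H_1(X;\ZZ)=H_2(X;\ZZ)=H_3(X;\QQ)=0$.

\begin{theoremA}
Let $M$ be a closed symplectic manifold, and let $P_0$ and $P_1$ be Hamiltonian fibrations with fibre $M$ over a finite connected complex $X$. If their characteristic maps are homotopic, then their Gauss-Manin $\infty$-local systems of $K$-modules are equivalent. In particular,
$$
K^*(P_0)\cong K^*(P_1)
$$
as $K^*(X)$-modules. If the characteristic map of $P_0$ is null, then $K^*(P_0)\cong K^*(X\times M)$.
\end{theoremA}

Nothing is assumed about torsion in $X$ or $M$, or about the Chern class of $M$. Our second theorem draws a conclusion in ordinary cohomology, for a range of primes that depends only on the dimension of the fibre.

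\begin{theoremB}
Let $P\to X$ be a Hamiltonian fibration over a connected CW complex, with closed fibre $M$ of dimension $2n$, and let $p$ be a prime.
\begin{enumerate}
\item[(i)] If the characteristic map is null and $p\geq n$, then the Serre spectral sequence mod $p$ degenerates at $E_2$, so that $H^*(P;\FF_p)\cong H^*(X;\FF_p)\otimes H^*(M;\FF_p)$.
\item[(ii)] If $P$ is trivial over the $3$-skeleton and $H^*(M;\ZZ)$ has no $p$-torsion, then the differentials $d_r$ of this spectral sequence vanish for $2\leq r<2p+3$.
\end{enumerate}
\end{theoremB}

The flag bundle of $E_8$ attains the bound in (ii) for $p=2,3,5$. It also shows that $K$ cannot be replaced in Theorem A by integral homology or by complex cobordism. The torsion in $\pi_1\Ham$ does affect $K$-theory. We do not know whether the rest of the characteristic map does. These examples, and an application to finite group actions, are in \S\ref{sec:examples}.

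The proof has two independent halves. Section~\ref{sec:seidel} shows that counting holomorphic sections identifies the Gauss-Manin systems at the two poles of a family of spheres in $B\Ham$. This is a family version of Seidel's map \cite{Seidel}, and its use for splitting follows \cite{LMP,LM,BPX}. Section~\ref{sec:localization} shows that a $3$-connected space always contains enough families of spheres to detect its mod $p$ $K$-theory, with any local coefficients. This is a $K$-theoretic analogue of Goodwillie's rational theorem \cite{Goodwillie} on the circle action on a free loop space; compare also \cite{BZN}. The Lie algebra of the structure group is replaced here by the spectral Lie algebra of Heuts \cite{Heuts}, and we argue with the word length filtration of its Chevalley-Eilenberg complex. The outside inputs are Heuts' theorem and the virtual fundamental classes of \cite{AMS,HS,AB}, all stated in Section~\ref{sec:prelim}.

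\begin{NotationConventions}
The manifold $(M,\omega)$ is closed, connected and symplectic. We write $K$ for the periodic complex $K$-theory spectrum, $K/p^k$ for the cofibre of multiplication by $p^k$ on it, and $MU$ for complex cobordism. Limits and colimits of spaces and spectra are homotopy limits and colimits. The circle group is $\TT$, equivariance is meant in the Borel sense, and $(-)_{h\TT}$ denotes homotopy orbits. We have $K^0(B\TT)=\ZZ[[u]]$, where $1+u$ is the class of the universal line bundle. For a complex line bundle $L\to Y$, the zero section and the section at infinity of $\PP(L\oplus\CC)\to Y$ are $\sigma_0$ and $\sigma_\infty$.
\end{NotationConventions}

\section{Preliminaries}\label{sec:prelim}
This section fixes our language for local systems and states the results from homotopy theory and symplectic topology on which we rely. For parametrized spectra we refer to \cite{MaySig}, and for Hamiltonian fibrations to \cite{LM,MS}.

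\subsection{$\infty$-Local systems of module spectra}\label{sec:loc}
For a ring spectrum $R$, let $\Loc_\infty(X;R)$ be the $\infty$-category of functors from the fundamental $\infty$-groupoid of $X$ to $R$-modules. When $X$ is connected, a morphism that is an equivalence on one stalk is an equivalence. The pullback $q^*$ along a map $q\colon Y\to X$ has a left adjoint $q_!$.

For a space $N$ over $X$, let $\Sigma^\infty_XN_+$ be the local system formed by the suspension spectra of the homotopy fibres of $N\to X$, with disjoint base points. The \emph{Gauss-Manin system} of a bundle $P\to X$ is
$$
\GM_R(P)=R\wedge\Sigma^\infty_XP_+.
$$
Its colimit is $R\wedge P_+$, and its morphisms to the constant system $R$ form the $R^*(X)$-module $R^*(P)$. If instead $P$ is a bundle over $Y$, then $q_!\GM_R(P)=R\wedge\Sigma_X^\infty P_+$.

An object $\Ccal$ of $\Loc_\infty(X;K)$ is \emph{finite} if it is built, by finitely many cofibre sequences, from shifts of objects $x_!K$ with $x\in X$. For instance, $K\wedge\Sigma^\infty_XN_+$ is finite if $N$ is a finite complex. Since $\Hom(x_!K,\Vcal)$ is the stalk $\Vcal_x$, the functor $\Hom(\Ccal,-)$ preserves colimits when $\Ccal$ is finite. Moreover, $\Hom(\Ccal,\Vcal)$ has finitely generated homotopy groups if the stalks of $\Vcal$ do.

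Given a finite $\Ccal$ and a prime power $p^k$, define for each local system of spectra $\Vcal$ on $X$
\begin{equation}\label{eq:test}
h_*(\Vcal)=\pi_*\Hom(\Ccal,K/p^k\wedge\Vcal).
\end{equation}
We call $h_*$ a \emph{test theory}. It takes cofibre sequences to long exact sequences, commutes with filtered colimits, inverts stalkwise $K/p$-equivalences, and is annihilated by $p^{2k}$. If a compact Lie group $\Gamma$ acts on $\Vcal$, the cap product makes $h_*(\Vcal_{h\Gamma})$ a $K^0(B\Gamma)$-module. If $\TT$ acts trivially on $\Vcal$, then
\begin{equation}\label{eq:beta}
h_*(\Vcal_{h\TT})=\bigoplus_{i\geq0}h_*(\Vcal)\,\beta_i,\qquad u\beta_{i+1}=\beta_i,\quad u\beta_0=0,
\end{equation}
and the map $\Vcal\to\Vcal_{h\TT}$ sends $a$ to $a\beta_0$.

\subsection{Spaces and spectral Lie algebras}
Fix a prime $p$. The Bousfield-Kuhn functor $\Phi$ goes from based spaces to $T(1)$-local spectra and preserves finite limits \cite{Bousfield,Kuhn}. Every $T(1)$-equivalence is a $K/p$-equivalence, so test theories do not notice $T(1)$-localization.

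Choose a finite suspension of type $2$ whose first nonzero homotopy group is in degree $d\geq3$. For a $d$-connected based space $Z$, let $L^f_1Z$ be the nullification of $Z_{(p)}$ with respect to this suspension. Let $M^f_1Z$ be the $d$-connected cover of the homotopy fibre of the rationalization map of $L_1^fZ$. The following is the height one case of the main theorem of \cite{Heuts}, together with the identification of the stabilization functor made there.

\begin{theorem}[Heuts]\label{thm:heuts}
The $\infty$-category of spaces of the form $M_1^fZ$ is equivalent to that of algebras over the spectral Lie operad in $T(1)$-local spectra. If $\gfrak_Z$ corresponds to $M^f_1Z$, then, naturally in $Z$, the underlying spectrum of $\gfrak_Z$ is $\Phi Z$, and the derived indecomposables of $\gfrak_Z$ are $L_{T(1)}\Sigma^\infty M_1^fZ$.
\end{theorem}

We also use the theorem of Anderson and Hodgkin \cite{AH}: an Eilenberg-MacLane space $K(\pi,i)$ is $K/p$-acyclic if $i\geq3$, or if $i=2$ and $\pi$ is a torsion group. Recall that a map with $K/p$-acyclic homotopy fibres is a $K/p$-equivalence.

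\begin{proposition}\label{prop:filtration}
There are functors $0=F_0\to F_1\to F_2\to\cdots$ from $d$-connected based spaces to spectra, and spectra $C_j$ with actions of the symmetric groups $\Sigma_j$, with natural chains of $K/p$-equivalences
$$
\operatorname{colim}_jF_jZ\sim\Sigma^\infty Z,\qquad
F_jZ/F_{j-1}Z\sim\big(C_j\wedge(\Phi Z)^{\wedge j}\big)_{h\Sigma_j}.
$$
\end{proposition}

\begin{proof}
The map $Z\to L_1^fZ$ is a $K/p$-equivalence, because complexes of type $2$ are $K/p$-acyclic. The fibre of the rationalization of $L_1^fZ$ has the same mod $p$ homology as $L_1^fZ$. This fibre is $(d-1)$-connected and has torsion homotopy groups, so passing to its $d$-connected cover is a $K/p$-equivalence by \cite{AH}. Hence $\Sigma^\infty Z$ is naturally $K/p$-equivalent to the derived indecomposables of $\gfrak=\gfrak_Z$.

Write $\mathcal O$ for the spectral Lie operad. The derived indecomposables are the realization of the bar construction, whose term in simplicial degree $i$ is
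$$
\bigoplus_{j\geq1}\big(\mathcal O^{\circ i}(j)\wedge\gfrak^{\wedge j}\big)_{h\Sigma_j}.
$$
No simplicial operator increases the word length $j$. Let $F_jZ$ be the realization of the summands of word length at most $j$. On the associated graded object, the action of $\mathcal O$ on $\gfrak$ is replaced by the trivial action. This gives the stated layers, with $C_j$ the part of arity $j$ of the bar construction of $\mathcal O$.
\end{proof}

\subsection{Virtual fundamental classes}
Let $N$ be a closed symplectic manifold with a tame almost complex structure, and let $A\in H_2(N;\ZZ)$. Let $\Mbar$ be the space of stable maps of genus zero and class $A$ with two marked points. Its expected dimension is $\delta=\dim N+2c_1(A)-2$.

\begin{theorem}\label{thm:vfc}
\leavevmode
\begin{enumerate}
\item[(a)] {\rm(Abouzaid-McLean-Smith \cite{AMS}; see also \cite[\S1.2]{HS} and \cite[\S2.2]{BPX}.)} The space $\Mbar$ is the zero set of a stably complex derived orbifold of dimension $\delta$. That is, it is the zero set of a continuous section $\mathfrak s$ of an orbibundle $\mathcal E$ over a smooth orbifold $\mathcal U$, where $T\mathcal U-\mathcal E$ is stably complex of rank $\delta$. The isotropy groups along $\Mbar$ are the automorphism groups of the stable maps.
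\item[(b)] {\rm(Abouzaid-Bai \cite{AB}.)} The natural transformation of homology theories from complex bordism to the bordism of stably complex derived orbifolds has a left inverse.
\end{enumerate}
\end{theorem}

A continuous map $e$ from $\Mbar$ to a finite based complex $T$ extends to a neighbourhood of $\Mbar$ in $\mathcal U$, uniquely up to homotopy after shrinking. Theorem~\ref{thm:vfc} therefore gives a class $[e]\in\widetilde{MU}_\delta(T)$, natural in $T$. We need only one way of computing it.

\begin{lemma}\label{lem:local}
Let $\mathcal R\subset\Mbar$ be a connected open set consisting of maps with smooth domain, no automorphisms, and surjective linearized Cauchy-Riemann operator. Suppose that $e$ takes the complement of a compact subset of $\mathcal R$ to the base point. Then the image of $[e]$ in $\widetilde H_\delta(T;\ZZ)$ is the pushforward of a fundamental class of the $\delta$-manifold $\mathcal R$.
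\end{lemma}

\begin{proof}
The reduced bordism class depends only on a neighbourhood of $\mathcal R$ in $\mathcal U$, which we may take to be a manifold. There $\mathfrak s$ can be perturbed to a transverse section. So the class comes from complex bordism, and the left inverse in (b) returns the class of the perturbed zero set. Its image in homology is the pushforward of the localized Euler class of $(\mathcal E,\mathfrak s)$.

It remains to see that this Euler class has multiplicity $\pm1$ along $\mathcal R$. In the chart of \cite{AMS}, reviewed in \cite[\S2.1]{HS}, one considers solutions of $\bar\partial v+\langle\eta\rangle=0$, where $\eta$ lies in a finite-dimensional space, together with a basis of the holomorphic sections of a line bundle on the domain. The section is $(\eta,\log\mathcal H)$, where $\mathcal H$ is the Gram matrix of the basis. Where the domain is smooth, the implicit function theorem makes the solutions a smooth manifold. At a point of $\mathcal R$, surjectivity of the linearized operator allows $\eta$ to be varied freely, and changing the basis varies $\log\mathcal H$ freely while keeping $\eta=0$. So the section is transverse there. The subsequent stabilization and smoothing of the chart do not change the localized Euler class.
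\end{proof}

\section{A localization theorem for families of spheres}\label{sec:localization}
This section contains the homotopy-theoretic half of the proof, and no symplectic geometry. Throughout, $X$ is a finite connected complex and $h_*$ is a test theory on $X$, as in \eqref{eq:test}. Constructions on spaces and spectra are applied to local systems stalk by stalk.

\subsection{Negligible circle actions}
Call a local system of spectra $\Vcal$ with a $\TT$-action \emph{negligible} if some power of $u$ annihilates $h_*(\Vcal_{h\TT})$. Negligible systems are closed under shifts, cofibres and extensions. Call $\Vcal$ \emph{induced} if it has the form $\TT_+\wedge\Vcal_0$, with $\TT$ acting on the first factor. By duality, a mapping spectrum $\operatorname{Map}(\TT_+,\Vcal_0)$ is induced.

\begin{lemma}\label{lem:neg}
If the cofibre of an equivariant map $\Vcal\to\Vcal'$ is induced, then the cofibre of
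$$
(C_j\wedge\Vcal^{\wedge j})_{h\Sigma_j}\longrightarrow(C_j\wedge\Vcal'^{\wedge j})_{h\Sigma_j}
$$
is negligible for every $j\geq 1$.
\end{lemma}

\begin{proof}
Let $\TT_+\wedge\Vcal_0$ be the cofibre of $\Vcal\to\Vcal'$. Filter $\Vcal'^{\wedge j}$ by the number $i$ of factors that come from this cofibre. We find that the cofibre in the statement has a finite filtration with layers
$$
\big((\TT^i)_+\wedge\Ycal\big)_{hH},\qquad H=\Sigma_i\times\Sigma_{j-i},\qquad \Ycal=C_j\wedge\Vcal_0^{\wedge i}\wedge\Vcal^{\wedge(j-i)},
$$
for $1\leq i\leq j$. The group $\Gamma=\TT\times H$ acts on the compact manifold $\TT^i$ with finite stabilizers, because $\TT$ acts freely. So $\TT^i$ has a finite equivariant cell structure with orbits $\Gamma/\Delta$, where $\Delta$ is finite. It is therefore enough to show that $u$ is nilpotent on $h_*$ of
$$
\big((\Gamma/\Delta)_+\wedge\Ycal\big)_{h\Gamma}=\Ycal_{h\Delta}.
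$$
Here $u$ acts through $K^0(B\Delta)$, where $(1+u)^{|\Delta|}=1$. Write $|\Delta|=p^vm$ with $m$ prime to $p$. In $\FF_p[[u]]$, the element $(1+u)^{|\Delta|}-1$ is a unit times $u^{p^v}$. Hence $u^{p^v}$ acts as a multiple of $p$, and $p$ acts nilpotently.
\end{proof}

\begin{proposition}\label{prop:localization}
Let $Z_0\to Z'\to Z$ be equivariant maps between local systems of $d$-connected based $\TT$-spaces on $X$. Suppose that $\TT$ acts trivially on $Z_0$, on $Z$ and on the composite map, and that the fibre of $\Phi Z'\to\Phi Z$ is induced. If $a\in h_*(\Sigma^\infty Z_0)$ maps to zero in $h_*(\Sigma^\infty Z)$, then it maps to zero in $h_*((\Sigma^\infty Z')_{h\TT})$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:filtration}, for some $j$ the class $a$ comes from a class $a_j\in h_*(F_jZ_0)$ that maps to zero in $h_*(F_jZ)$. By Lemma~\ref{lem:neg} and induction on the filtration, the cofibre of $F_jZ'\to F_jZ$ is negligible. So there is an integer $m$ such that $u^m$ annihilates the kernel of
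$$
h_*\big((F_jZ')_{h\TT}\big)\longrightarrow h_*\big((F_jZ)_{h\TT}\big).
$$
In the notation of \eqref{eq:beta}, let $z$ be the image of $a_j\beta_m$ in $h_*((F_jZ')_{h\TT})$. Then $z$ lies in this kernel, so $u^mz=0$. But $u^mz$ is the image of $a_j\beta_0$.
\end{proof}

\subsection{Detection by families of spheres}\label{sec:detect}
Let $f\colon\Bcal\to X$ be a fibration with a section $s$. Call it \emph{admissible} if its fibres are $2$-connected and their third homotopy groups are torsion. Let $P\to\Bcal$ be a fibre bundle. For a map $Y\to\Bcal$, let $P_Y$ be the pullback of $P$, regarded as a space over $X$, and put
$$
\Pcal(Y)=\Sigma^\infty_X(P_Y)_+.
$$
In $\Pcal(X)$, the space $X$ maps to $\Bcal$ by $s$.

\begin{theorem}\label{thm:detect}
Suppose that $f$ is admissible and that $a\in h_*(\Pcal(X))$ maps to zero in $h_*(\Pcal(\Bcal))$. Then there are a finite connected complex $Y\supset X$, a retraction $q\colon Y\to X$, a line bundle $L\to Y$, and a map $g\colon\PP(L\oplus\CC)\to\Bcal$ over $X$, with the following properties.
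\begin{enumerate}
\item[(a)] $g\sigma_\infty=sq$, and $g$ is constant on the fibre over each point of $X\subset Y$.
\item[(b)] The class $a$ maps to zero in $h_*(\Pcal(Y))$, where $Y$ maps to $\Bcal$ by $g\sigma_0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Use $s$ to give the fibres $\Bcal_x$ base points, and let $\Bcal'\to\Bcal$ be the fibrewise $(d+2)$-connected cover. The homotopy fibres of this map have finitely many homotopy groups. These lie in degrees at least $2$, and the one in degree $2$ is torsion. By \cite{AH}, the fibres are $K/p$-acyclic, so $\Pcal(\Bcal')\to\Pcal(\Bcal)$ is a $K/p$-equivalence. We may therefore assume that each $\Bcal_x$ is $(d+2)$-connected.

Let $\Scal\to X$ have as fibre over $x$ the space of maps $\gamma\colon \PP^1\to\Bcal_x$ with $\gamma(\infty)=s(x)$. The circle acts by rotating $\PP^1$, and evaluation at $0$ is an invariant fibration $\Scal\to\Bcal$. Its fibre over $s(x)$ is the space of based maps
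$$
\PP^1/\{0,\infty\}=\TT_+\wedge S^1\longrightarrow\Bcal_x.
$$
This space is $d$-connected, and $\Phi$ takes it to the induced spectrum $\operatorname{Map}(\TT_+,\Sigma^{-1}\Phi\Bcal_x)$.

Fix $m>d$. Let $Z\to\Bcal$ be the bundle obtained from $P$ by replacing each fibre $F$ with $S^m\wedge F_+$. It has a section given by the base points. Let $Z'$ and $Z_0$ be its pullbacks to $\Scal$ and to $X$. We regard $Z_0$, $Z'$ and $Z$ as local systems of based spaces on $X$; all their stalks are $d$-connected. The constant spheres give an equivariant map $Z_0\to Z'$. The fibre of $Z'\to Z$ is that of $\Scal\to\Bcal$, so the hypotheses of Proposition~\ref{prop:localization} hold.

The section of $Z$ gives a splitting
$$
\Sigma^\infty Z\simeq\Sigma^\infty\Bcal\vee\Sigma^m\Pcal(\Bcal),
$$
and $\Sigma^\infty Z_0=\Sigma^m\Pcal(X)$ maps into the second summand. Thus the $m$-fold suspension of $a$ maps to zero in $h_*(\Sigma^\infty Z)$, and hence in $h_*((\Sigma^\infty Z')_{h\TT})$. Collapsing the section of $Z'$ gives an equivariant map $\Sigma^\infty Z'\to\Sigma^m\Pcal(\Scal)$. We conclude that $a$ maps to zero in $h_*$ of
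$$
\Pcal(\Scal)_{h\TT}=\Pcal(\Scal_{h\TT}).
$$

The space $\Scal_{h\TT}$ is connected, and $h_*$ commutes with filtered colimits. So $a$ already maps to zero in $h_*(\Pcal(Y))$ for some finite connected complex $Y\supset X$ and some map $Y\to\Scal_{h\TT}$ extending the given one on $X$. Such a map consists of a circle bundle over $Y$ and an equivariant map from its total space to $\Scal$. Equivalently, it consists of $L$, $q$ and $g$ with $g\sigma_\infty=sq$. Over $X$ the spheres are constant, as required.
\end{proof}

\section{Seidel maps in families}\label{sec:seidel}
We now turn to the symplectic half of the proof. The goal of this section is the following result.

\begin{theorem}\label{thm:seidel}
Let $L\to Y$ be a line bundle over a finite connected complex, and let $Q$ be a Hamiltonian fibration with fibre $M$ over $W=\PP(L\oplus\CC)$. Suppose that $Q$ is trivial over one fibre $W_{y_0}$. Then there is an equivalence of $\infty$-local systems on $Y$
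$$
\GM_{MU}(\sigma_0^*Q)\simeq\GM_{MU}(\sigma_\infty^*Q).
$$
\end{theorem}

\subsection{Embedding in a closed manifold}
Our curves will lie in an open manifold, whereas Theorem~\ref{thm:vfc} concerns closed ones. The next lemma removes this difference.

\begin{lemma}\label{lem:embed}
Let $(Q,J)$ be an almost complex manifold, and suppose that a closed $2$-form $\Omega$ tames $J$ along a compact set $C$. Then there are a neighbourhood $U$ of $C$, a ball $\mathbb B\subset\CC^l$, and a holomorphic open embedding of $U\times\mathbb B$ into a closed symplectic manifold with a tame almost complex structure.
\end{lemma}

\begin{proof}
Shrink $Q$ to the interior of a compact manifold with boundary on which $\Omega$ tames $J$. After perturbing and rescaling $\Omega$, we may assume that its class is integral.

Choose a map $f_1$ from $Q$ to a complex Grassmannian $\mathrm{Gr}$ with $f_1^*\gamma\cong TQ$, where $\gamma$ is the tautological bundle. Let $\omega_1$ be an integral K\"ahler form on $\mathrm{Gr}$, and let $\omega_2$ be the Fubini-Study form representing the hyperplane class of $\PP^b$. For $b$ large there is a map $f_2\colon Q\to\PP^b$ with $f_2^*[\omega_2]=[\Omega]-f_1^*[\omega_1]$.

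On $N_0=\mathrm{Gr}\times\PP^b$, choose a complex vector bundle $\xi$ such that $TN_0\oplus\xi\cong\gamma\oplus\CC^l$ with $l>\dim Q+2$. The closed manifold $N=\PP(\xi\oplus\CC)$ has a symplectic form $\omega_N$ for which the zero section is $(N_0,\omega_1+\omega_2)$, with symplectic normal bundle $\xi$; this is the coupling construction \cite[Chapter 6]{MS}. The map $f=(f_1,f_2)\colon Q\to N_0\subset N$ then satisfies
$$
f^*[\omega_N]=[\Omega],\qquad f^*TN\cong TQ\oplus\CC^l.
$$
By the choice of $l$, we may deform $f$ to an embedding, and any two injective bundle maps $TQ\to f^*TN$ are homotopic. In particular $df$ is homotopic to the inclusion of the first summand.

These are the hypotheses of Gromov's $h$-principle for symplectic embeddings of codimension at least four \cite[Theorem 12.1.1]{EM}. It yields a symplectic embedding $Q\to N$ whose differential is homotopic to that inclusion through symplectic injections. Its symplectic normal bundle is therefore trivial. By the symplectic neighbourhood theorem, the product of a neighbourhood of $C$ with a small ball embeds symplectically in $N$. After shrinking both factors, the product almost complex structure extends to a tame one on $N$.
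\end{proof}

\subsection{Construction of the equivalence}
\begin{proof}[Proof of Theorem~\ref{thm:seidel}]
\emph{Step 1: a complex base.} Embed $Y$ in some $\CC^a$, and choose a map $Y\to\PP^b$ classifying $L$. The graph of this map is a retract of an open neighbourhood $S\subset\CC^a\times\PP^b$. After shrinking $S$, the tautological holomorphic line bundle on $S$ is the pullback of $L$ by the retraction. So $W$ extends to a holomorphic $\PP^1$-bundle over $S$ with K\"ahler total space, and $Q$ extends to a Hamiltonian fibration over it, which we may take to be smooth. We keep the names $\pi\colon Q\to W$ for these extensions. Since $Q$ is Hamiltonian, it carries a closed $2$-form $\tau$ that restricts to $\omega$ on every fibre \cite[\S1.1]{LM}.

Over a small ball $S_1\subset S$ around $y_0$, identify $W$ holomorphically with $S_1\times\PP^1$, and $Q$ with $S_1\times\PP^1\times M$. Choose an almost complex structure $J$ on $Q$ such that $\pi$ is holomorphic, $\omega$ tames $J$ on the fibres of $\pi$, and $J$ is a product over $S_1$. If $\omega_W$ is a K\"ahler form and $c$ is large, then $\tau+c\,\pi^*\omega_W$ tames $J$ along the compact set $Q|_Y$.

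Apply Lemma~\ref{lem:embed}, and replace $S$ by the product of a smaller neighbourhood of $Y$ with the ball $\mathbb B$. After this change $(Q,J)$ is an open subset of a closed symplectic manifold $N$ with a tame almost complex structure. We shrink $S_1$ accordingly.

\smallskip
\emph{Step 2: the curves.} Let $A\in H_2(Q;\ZZ)$ be the class of $\{y_0\}\times\PP^1\times\{\mathrm{pt}\}$, and form the moduli space $\Mbar$ for its image in $H_2(N;\ZZ)$. Since $c_1(A)=2$, the expected dimension is $\dim Q+2$. Let $\Mbar_Q\subset\Mbar$ be the open set of stable maps that lie in $Q$ and represent $A$ there.

The projection of such a map to the K\"ahler manifold $S$ is holomorphic and has zero area, so it is constant. This defines a map $\Mbar_Q\to S$. It is proper, because $Q\to S$ is proper, $\Mbar$ is compact, and the class in $H_2(Q;\ZZ)$ is locally constant among maps that lie in $Q$.

Over a point of $S_1$, an element of $\Mbar_Q$ is a pair of holomorphic maps to $\PP^1$ and $M$. Evaluating $\omega_W$ on $A$ shows that the first has degree one. Evaluating $\tau$ then shows that the second has zero area, and so is constant. Let $\mathcal R$ be the set of these elements whose two marked points have distinct images. Stability forces their domains to be smooth, so
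\begin{equation}\label{eq:R}
\mathcal R=S_1\times M\times\{(z_1,z_2)\in\PP^1\times\PP^1\mid z_1\neq z_2\}.
\end{equation}
These maps have no automorphisms. Their linearized operator is the standard one on the sum of $\mathcal O(2)$ and a trivial bundle, which is surjective.

\smallskip
\emph{Step 3: the morphism.} Choose a compact neighbourhood $S'\subset S$ of $Y$ with smooth boundary, and shrink $S_1$ to lie in its interior. Let $V=Q|_{S'}$, and let $V_\infty\subset V$ be the part over $\sigma_\infty$. Define
$$
e\colon\Mbar\longrightarrow(V\times_{S'}V)/(\partial V\times_{S'}V)
$$
to be $(\ev_1,\ev_2)$ on the elements of $\Mbar_Q$ that lie over $S'$, and the base point elsewhere. This map is continuous, since $\Mbar_Q$ is open in $\Mbar$ and proper over $S$.

The submanifold $V\times_{S'}V_\infty$ has a complex normal line bundle. Collapsing onto its Thom space and applying the Thom isomorphism turns $[e]$ into a class
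$$
\zeta\in MU_{\dim V}\big(V\times_{S'}V_\infty,\ \partial V\times_{S'}V_\infty\big).
$$
This is the homology of $(V,\partial V)$ with coefficients in the pullback of $\GM_{MU}(V_\infty\to S')$. Since $V$ is almost complex, Poincar\'e duality identifies $\zeta$ with a class of degree zero in the cohomology of $V$ with the same coefficients. Such a class is a morphism of local systems on $S'$
$$
r\colon\GM_{MU}(V\to S')\longrightarrow\GM_{MU}(V_\infty\to S').
$$
Restricting $r$ to $\sigma_0^*Q\subset V$ and to $Y$, we obtain $r_0\colon\GM_{MU}(\sigma_0^*Q)\to\GM_{MU}(\sigma_\infty^*Q)$.

\smallskip
\emph{Step 4: invertibility.} It suffices to check that the stalk of $r_0$ at $y_0$ is an equivalence. Let $D\subset S_1\times\PP^1$ be a small closed ball around $\sigma_0(y_0)$, disjoint from the closed tubular neighbourhood of $\sigma_\infty$ used in Step 3. Under Poincar\'e duality, restricting $r$ to $D\times M\subset V$ corresponds to collapsing everything outside $D\times M$ in the first factor.

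After this collapse and the collapse onto the Thom space, $e$ takes the complement of a compact subset of $\mathcal R$ to the base point. By Lemma~\ref{lem:local} and \eqref{eq:R}, the image of $\zeta$ in
$$
H_*(D\times M\times M,\ \partial D\times M\times M;\ZZ)
$$
is, up to sign, the fundamental class of the product of $D$ with the diagonal. This class is dual to the identity of $M$. So the stalk $MU\wedge M_+\to MU\wedge M_+$ of $r_0$ becomes $\pm\mathrm{id}$ after applying $H\ZZ\wedge_{MU}-$. A map of bounded below $MU$-modules with this property is an equivalence.
\end{proof}

\section{The Gauss-Manin system of a Hamiltonian fibration}
In this section the two halves are combined to prove Theorems A and B. We end with examples.

\subsection{Complex $K$-theory}
We keep the notation of \S\ref{sec:detect}.

\begin{proposition}\label{prop:inj}
Let $f\colon\Bcal\to X$ be admissible, and let $P\to\Bcal$ be a Hamiltonian fibration. Then $h_*(\Pcal(X))\to h_*(\Pcal(\Bcal))$ is injective for every test theory $h_*$.
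\end{proposition}

\begin{proof}
Let $a$ be in the kernel, and take $Y$, $q$, $L$ and $g$ from Theorem~\ref{thm:detect}. By part (a) of that theorem, Theorem~\ref{thm:seidel} applies to $g^*P$ and gives an equivalence
$$
\GM_{MU}\big((g\sigma_0)^*P\big)\simeq q^*\GM_{MU}(s^*P).
$$
Its adjoint is a morphism $MU\wedge\Pcal(Y)\to MU\wedge\Pcal(X)$. The composite of this morphism with $MU\wedge\Pcal(X)\to MU\wedge\Pcal(Y)$ is the restriction of the equivalence to $X$, so it is invertible. Since $K/p^k$ is an $MU$-module, $h_*(\Pcal(X))\to h_*(\Pcal(Y))$ is injective. By part (b), $a=0$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Regard $B\Ham\to\overline B$ as a fibration. Its fibre is $2$-connected, and the third homotopy group of the fibre is the torsion subgroup of $\pi_3B\Ham$. Let $f\colon\Bcal\to X$ be its pullback along the characteristic map of $P_0$, and let $P\to\Bcal$ be the pullback of the universal Hamiltonian fibration. By hypothesis, $f$ has sections $s_0$ and $s_1$ with $s_i^*P\cong P_i$. With $s=s_0$, it is admissible, and $K\wedge\Pcal(X)=\GM_K(P_0)$.

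Let $Y$ consist of two copies of $X$ joined by an arc. Map $Y$ to $\Bcal$ by $s_0$, $s_1$ and a path in a fibre of $f$, and let $q\colon Y\to X$ be the composite with $f$. The first copy of $X$ gives a fibre sequence of finite objects of $\Loc_\infty(X;K)$
$$
\Ccal\xrightarrow{\ \varphi\ }K\wedge\Pcal(X)\xrightarrow{\ \iota\ }K\wedge\Pcal(Y).
$$
Consider the test theory defined by this $\Ccal$ and a prime power $p^k$. The reduction of $\varphi$ mod $p^k$ is an element of $h_0(\Pcal(X))$. It maps to zero in $h_0(\Pcal(Y))$, and hence in $h_0(\Pcal(\Bcal))$. By Proposition~\ref{prop:inj} it vanishes.

Thus $\varphi$ is divisible by every prime power in $\pi_0\Hom(\Ccal,\GM_K(P_0))$. This group is finitely generated, by \S\ref{sec:loc}. So $\varphi=0$, and $\iota$ has a left inverse.

The adjoint of this left inverse is a morphism $\GM_K(P_Y)\to q^*\GM_K(P_0)$ of local systems on $Y$ that restricts to the identity on the first copy of $X$. Since $Y$ is connected, it is an equivalence. Its restriction to the second copy is an equivalence $\GM_K(P_1)\simeq\GM_K(P_0)$. The last assertion is the case $P_1=X\times M$.
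\end{proof}

\subsection{Ordinary cohomology mod $p$}
For a finite complex $Z$, put $\kappa(Z)=\dim K^*(Z;\ZZ/p)$, with $K$-theory graded by $\ZZ/2$, and $b(Z)=\dim H^*(Z;\FF_p)$. Both numbers are multiplicative. The Atiyah-Hirzebruch spectral sequence gives $\kappa(Z)\leq b(Z)$, with equality exactly when it degenerates. Its differentials of length less than $2p-1$ vanish, and it degenerates if $H^*(Z;\ZZ)$ has no $p$-torsion.

\begin{lemma}\label{lem:range}
Let $P\to X$ be a Hamiltonian fibration with null characteristic map over a $(c-1)$-connected complex, where $c\geq2$. If $\kappa(M)=b(M)$, then the Serre differentials $d_r$ mod $p$ vanish for $2\leq r\leq2p-2+c$.
\end{lemma}

\begin{proof}
We may assume that $X$ has one $0$-cell and no other cells of dimension less than $c$. Suppose that $d_r$ is the first nonzero differential and that $r\leq2p-2+c$. By linearity over $H^*(X;\FF_p)$, it is nonzero as a map
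$$
H^*(M;\FF_p)\longrightarrow H^r(X;\FF_p)\otimes H^*(M;\FF_p).
$$
It therefore stays nonzero over some finite subcomplex $Z$ of dimension at most $r$. Hence $b(P_Z)<b(Z)\,b(M)$.

The reduced cohomology of $Z$ lies in degrees from $c$ to $r$, and $r-c<2p-1$. So $\kappa(Z)=b(Z)$. Theorem A now gives
$$
b(P_Z)\geq\kappa(P_Z)=\kappa(Z)\,\kappa(M)=b(Z)\,b(M),
$$
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem B]
The vanishing of all differentials up to a given page is preserved by pullback. In case (ii) the fibration is pulled back from the quotient of $X$ by its $3$-skeleton, which is $3$-connected. Lemma~\ref{lem:range} applies with $c=4$.

In case (i) it is pulled back from the fibre of $B\Ham\to\overline B$, which is $2$-connected. We claim that $\kappa(M)=b(M)$. A nonzero Atiyah-Hirzebruch differential for $M$ would start in positive degree and have length at least $2p-1$. Since $2n\leq2p$, it would hit the top class. This is impossible, because $M$ is $K$-orientable. By Lemma~\ref{lem:range} with $c=3$, the Serre differentials vanish for $r\leq2p+1$. They vanish for $r>2n+1$ for reasons of dimension, and $2n+1\leq 2p+1$.
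\end{proof}

\subsection{Examples}\label{sec:examples}

\begin{example}
The characteristic map does affect $K$-theory. Let $X=S^2\cup_2e^3$, and let $P\to X$ be the $S^2$-bundle with structure group $SO(3)$ and $w_2\neq0$. Its Euler class generates $H^3(X;\ZZ)=\ZZ/2$. By the Gysin sequence, the only nonzero integral cohomology group of $P$ in odd degree is $H^5(P;\ZZ)=\ZZ/2$. So $K^1(P)$ has order at most $2$, whereas $K^1(X\times S^2)=(\ZZ/2)^2$.
\end{example}

\begin{example}
The bundle $E_8/T\to BT\to BE_8$ is Hamiltonian, its base is $3$-connected, and its fibre has torsion-free cohomology. Since $\pi_i(E_8)=0$ for $4\leq i\leq14$ \cite{BS}, the spaces $BE_8$ and $K(\ZZ,4)$ have the same cohomology in degrees up to $15$. For $p=2,3,5$, applying $\beta P^1$ to the class of degree $4$ (or $Sq^3$, if $p=2$) therefore gives a nonzero element of $H^{2p+3}(BE_8;\FF_p)$.

This element has odd degree, so it vanishes on $BT$ and must be hit by a differential. By Theorem B that differential is $d_{2p+3}$. Thus the bound in Theorem B(ii) is attained. Moreover, over a large finite skeleton of $BE_8$, the Gauss-Manin system is constant with coefficients in $K$, but not with coefficients in $H\FF_p$, $H\ZZ$ or $MU$.
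\end{example}

Classifying spaces of finite groups are bases whose reduced homology is all torsion. For them, Theorem A gives a geometric statement.

\begin{corollary}
Let $\Gamma$ be a finite group with $H_1(\Gamma;\ZZ)=H_2(\Gamma;\ZZ)=0$, acting on $M$ by Hamiltonian diffeomorphisms. If $g\in\Gamma$ has prime power order, then its centralizer $C(g)$ acts trivially on $H^*(M^g;\QQ)$. In particular, $C(g)$ preserves each component of the fixed set $M^g$.
\end{corollary}

\begin{proof}
Let $g$ have order a power of $p$, and let $K_p$ be $p$-adic $K$-theory. Since $H_3(\Gamma;\QQ)=0$, the characteristic map of $M_{h\Gamma}\to B\Gamma$ is null. Let $P_j$ be the part of $M_{h\Gamma}$ over the $j$th finite skeleton of $B\Gamma$. By Theorem A, the classes in the compact group $[\Sigma^\infty (P_j)_+,K_p\wedge M_+]$ that restrict to the unit map on $M$ form a nonempty closed set. These sets have nonempty inverse limit. So $\GM_{K_p}(M_{h\Gamma})$ is constant, and it remains constant on $BH$ for every subgroup $H$.

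Character theory \cite{HKR} gives an isomorphism of modules over the ring of class functions
$$
K_p^*(M_{hH})\otimes_{\ZZ_p}\overline{\QQ}_p\cong\bigoplus_{[x]}H^*(M^x;\overline{\QQ}_p)^{C_H(x)},
$$
where $[x]$ runs over the conjugacy classes in $H$ of elements of $p$-power order. As the local system is constant, every summand has dimension $\dim H^*(M;\QQ)$. Taking $H=\Gamma$ and $H=\langle g\rangle$, we find that $H^*(M^g;\QQ)^{C(g)}$ and $H^*(M^g;\QQ)$ have the same dimension.
\end{proof}

\end{document}
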